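\documentclass[a4paper, 11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Frob}{\mathrm{Frob}}
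\newcommand{\Sel}{\mathrm{Sel}^2}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\codim}{codim}

\title{\vspace{-\baselineskip}\sffamily\bfseries Counting twists of rank one over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over a number field with a rational point of order $2$ and a quadratic twist of root number $-1$. We prove that $\gg X^{1/2}$ quadratic twists of $E$ of norm at most $X$ have rank exactly $1$. They come from a positive proportion of the fibers of one elliptic fibration.
\end{abstract}

\section{Introduction}
\subsection{Ranks of quadratic twists}
Let $E$ be an elliptic curve over a number field $K$. Goldfeld's conjecture predicts that almost every quadratic twist $E^t$ of root number $-1$ has rank $1$. Over $\Q$, where Heegner points are available, a proof has been announced in \cite{OAI} following the work of Smith \cite{Smi25}. Over a general number field, Smith's method \cite{Smi22} still bounds the rank from above for most $E$, but there is no comparable supply of points.

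Koymans and Pagano \cite[Theorem 1.3]{KP} proved that infinitely many twists have rank $1$ if $E$ has full rational $2$-torsion and is $3$-generic. The latter condition asks, among other things, for nine primes of split multiplicative reduction, and they posed the problem of weakening it. The following consequence of our main theorem removes it, needs only one point of order $2$, and is quantitative. For $t \in K^\ast/K^{\ast 2}$, let $|t|$ be the product of the norms of the primes at which $t$ has odd valuation.

\begin{corollary}
\label{cCount}
Let $E$ be an elliptic curve over a number field $K$ with $E(K)[2] \neq 0$. Assume that some quadratic twist of $E$ has root number $-1$. Then, for all large $X$,
$$
\#\{t \in K^\ast/K^{\ast 2} : |t| \leq X, \ \rk E^t(K) = 1\} \gg_{E, K} X^{1/2}.
$$
\end{corollary}

The assumption on the root number holds whenever $K$ has a real place or $j(E)$ is not integral \cite{DD1}. If it fails, a twist of rank $1$ would have infinite Tate--Shafarevich group, by Lemma \ref{lParity}.

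Descent has been combined with linear patterns of primes in several other works. Zywina \cite{Zyw1, Zyw2} obtains infinitely many curves of each rank $r \leq 4$ over every number field, Koymans--Morgan \cite{KM} treat hyperelliptic Jacobians, and Achenjang--Woo \cite{AW} find twists of rank $2$ over $\Q$. These works, like \cite{KP}, specialize a family at parameters where the factors of the discriminant take essentially prime values. Such parameters have density zero.

Much more is expected. By Silverman's conjecture \cite{Sil}, almost every fiber of an elliptic fibration should have the least rank allowed by the generic rank and the root number. For twists by polynomial values, Koymans--Pagano--Sofos \cite{KPS} found the order of magnitude of the $2$-Selmer moments, and Bortolussi \cite{Bor} found the first moment for twists of the congruent number curve by a random polynomial. Neither result gives a positive proportion of fibers of a specified rank in a given fibration.

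For $E: y^2 = f(x)$, we study the fibration whose fiber at $x$ is $E^{f(x)}$. It has an obvious section of infinite order, and every twist of positive rank occurs as a fiber. Write $H$ for the multiplicative Weil height relative to $K$.

\begin{mydef}
We call $E$ \emph{isolated} if no curve that is $2$-isogenous to $E$ over $K$ has all its $2$-torsion defined over $K(E[2])$.
\end{mydef}

\noindent The $3$-generic curves of \cite{KP} are isolated and have a twist of root number $-1$.

\begin{theorem}
\label{tMain}
Let $E$ be an elliptic curve over a number field $K$ with $E(K)[2] \neq 0$. Assume that some quadratic twist of $E$ has root number $-1$. Then there is a curve $E_1: y^2 = f(x)$, isogenous to $E$ over $K$, such that
$$
\rk E_1^{f(x)}(K) = 1 \quad \text{ and } \quad \Sha(E_1^{f(x)}/K)[2] = 0
$$
for a set of $x \in K$ of positive lower density with respect to $H$. If $E$ is isolated, one may take $E_1 = E$.
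\end{theorem}

The values of $f$ form a sparse set of twists, so Theorem \ref{tMain} does not follow from Goldfeld's conjecture. It appears to be new even for $K = \Q$. It falls short of the expected truth in two ways. Our density is small and not explicit, and curves with $E(K)[2] = 0$ are not covered. For those curves our approach would require simultaneous control over the factorization of a linear form and an irreducible binary cubic form.

\subsection{Method of proof}
Write $x = a/b$, so that the twist is a binary quartic form in $a$ and $b$. We let each irreducible factor of this form take a value $\m\q$, where $\q$ is prime and $\m$ has norm at most a small power of the height. Kai's theorem \cite{Kai} implies that a positive proportion of pairs $(a, b)$ have this shape. A quadratic factor is handled by K\'atai's argument \cite{Kat}, as in Frantzikinakis--Host \cite{FH}; see also \cite{GS}.

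The Selmer group is then the radical of an alternating matrix of Legendre symbols, whose size tends to infinity. We do not prove that all these symbols equidistribute. We use only a bounded number of diagonal entries as \emph{switches}. A Markov chain in the spirit of \cite{SD, Kane, KMR2} shows that, for all but a small proportion of pairs, some setting of the switches makes the Selmer group minimal. An upper bound sieve suffices for this step. We then show that the switches are equidistributed when all other symbols are fixed. Here Cauchy--Schwarz removes the primality conditions, and the differencing method of Graham--Ringrose \cite{GR} removes the one symbol between large primes that reciprocity does not determine.

Isogenies can force the $2$-Selmer group of every twist to be large \cite{Kla}. We avoid this by moving along the balanced isogenies of \cite{Smi25}, and then we construct one auxiliary twist with a suitable Selmer class. Pre-twisting is an idea of Koymans and Pagano. In our version, the local components of this one class replace the primes of multiplicative reduction used in \cite{KP}.

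\subsection{Layout of the paper}
Section \ref{sBack} sets up the descent, the Markov chain and the analytic tools. Section \ref{sMain} reduces Theorem \ref{tMain} to four statements and proves them in turn. Corollary \ref{cCount} is deduced in Section \ref{sCor}.

\section{Background theory}
\label{sBack}
We write $n = [K : \Q]$, $|\fa|$ for the norm of an ideal, and $[c, \p] \in \F$ for the additive Legendre symbol. Dimensions are over $\F$.

\subsection{Local conditions}
Let $E: y^2 = f(x)$ with $f \in O_K[x]$ a monic cubic and $f(0) = 0$. Put $V := E[2]$, with Weil pairing $e: V \times V \to \F$. Put $K' := K(V) = K(\sqrt{\Delta})$ and $G := \mathrm{Gal}(K'/K)$. Fix a finite set $S$ of places, containing the infinite places and the divisors of $6 \, \mathrm{disc}(f)$, such that the rings of $S$-integers of $K$ and $K'$ are principal.

A prime $\p \notin S$ is \emph{split} if it splits completely in $K'$, and \emph{inert} otherwise. Put $V_\p := E(K_\p)[2]$. This is $V^G$ for inert $\p$. For split $\p$ we identify it with $V$ by choosing a prime of $K'$ above $\p$. Evaluation on tame inertia gives a map $\partial_\p: H^1(K_\p, V) \to V_\p$, whose kernel consists of the unramified classes. The Tate pairing of an unramified class $\eta$ with a class $\xi$ is $e(\eta(\Frob_\p), \partial_\p \xi)$.

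We identify $E^t[2]$ with $V$. We write $\delta_t$ for the Kummer maps of $E^t$ and $W_v(t) \subseteq H^1(K_v, V)$ for the local image.

\begin{lemma}
\label{lLocal}
\begin{enumerate}
\item[(i)] There are quadratic forms $\theta_v$ on $H^1(K_v, V)$, independent of $t$ and with the Tate pairing as bilinear form, such that every $W_v(t)$ is Lagrangian. The sum $\sum_v \theta_v$ vanishes on $H^1(K, V)$.
\item[(ii)] We have $\delta_t(T) = \delta_1(T) + t \cup T$ over any field of definition of $T \in V$.
\item[(iii)] Let $\p \notin S$. If $t$ has even valuation at $\p$, then $W_\p(t) = \ker \partial_\p$. Otherwise $W_\p(t) = \delta_t(V_\p)$ and $\partial_\p \delta_t(T) = T$.
\item[(iv)] The classes of $H^1(K, V)$ unramified outside $S$ embed in $\bigoplus_{v \in S} H^1(K_v, V)$, and the image is its own annihilator. The same holds for the $S$-units modulo squares of $K$ and of $K'$, with the Hilbert pairing.
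\end{enumerate}
\end{lemma}

\begin{proof}
For (i), see \cite[Section 4]{PR} and \cite[Lemma 5.2]{KMR}. Part (ii) follows from the definition of the Kummer cocycle. It implies the ramified case of (iii), since $\dim W_\p(t) = \dim V_\p$. The unramified case is standard. Part (iv) is Poitou--Tate duality together with our assumption on the class groups.
\end{proof}

We call $t$ \emph{$S$-trivial} if it is a square at every place of $S$. We then write $P_t$ for the set of primes at which $t$ has odd valuation.

\subsection{Root numbers and isogenies}
\begin{lemma}
\label{lParity}
The root number of $E$ is $-1$ if and only if its $2^\infty$-Selmer corank is odd, and this holds if and only if $\dim \Sel(E/K) - \dim V^G$ is odd.
\end{lemma}

\begin{proof}
The first equivalence is the $2$-parity theorem for curves with a rational $2$-isogeny \cite{DD2}. The second holds because the Cassels--Tate pairing is alternating.
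\end{proof}

A \emph{line} is a $G$-stable subgroup $\ell \subseteq V$ of order $2$. Let $\phi: E \to E/\ell$ be the quotient map and let $K(\sqrt{\Delta_\ell})$ be the $2$-division field of $E/\ell$. We view $\Delta$ and $\Delta_\ell$ in $K^\ast/K^{\ast 2}$. Define
$$
\tau(E, \ell) := \sum_v \left(\dim \frac{(E/\ell)(K_v)}{\phi(E(K_v))} - 1\right).
$$
The terms outside $S$ vanish. If $t$ is $S$-trivial and $\p \in P_t$, then neither $E^t$ nor $E^t/\ell$ has a $K_\p$-point of order $4$. Comparing their $2$-torsion gives
\begin{equation}
\label{eTau}
\tau(E^t, \ell) = \tau(E, \ell) + \#\{\p \in P_t : [\Delta_\ell, \p] = 0\} - \#\{\p \in P_t : [\Delta, \p] = 0\}.
\end{equation}

\begin{mydef}
We call $E$ \emph{reduced} if two conditions hold for every line $\ell$. If $\Delta_\ell = \Delta$, then $\tau(E, \ell) \leq 0$. If $\Delta \neq 1$, then $\Delta_\ell \neq 1$.
\end{mydef}

Every twist of an isolated curve is reduced. By \eqref{eTau}, so is every $S$-trivial twist of a reduced curve.

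\begin{lemma}
\label{lReduced}
The curve $E$ is isogenous over $K$ to a reduced curve with a rational point of order $2$.
\end{lemma}

\begin{proof}
If $\Delta \neq 1 = \Delta_\ell$, first replace $E$ by $E/\ell$. Then keep dividing by lines with $\Delta_\ell = \Delta$ and $\tau(E, \ell) > 0$. If this process stops, we have a reduced curve. Otherwise we revisit a curve $E'$, as the isogeny class is finite. The ratio $|\mathrm{coker}|/|\ker|$ is multiplicative under composition, so we get an endomorphism $\psi$ of $E'$ of $2$-power degree with
$$
\prod_{v \in S} \frac{|E'(K_v)/\psi E'(K_v)|}{|E'(K_v)[\psi]|} > 1.
$$
Let $c \in K^\ast$ be the scalar by which $\psi$ acts on the tangent space. It is an $S$-unit. Comparing Haar measures shows that the factor at $v$ is $|c|_v^{-1}$, which contradicts the product formula.
\end{proof}

\subsection{Selmer groups as radicals}
For split $\p$, put $k_\p := K'$ and let $\fP$ be the chosen prime above $\p$. For inert $\p$, put $k_\p := K$ and $\fP := \p$. The \emph{class} of $\p$ is its splitting type together with the functional $[\,\cdot\,, \fP]$ on the $S$-units of $k_\p$. A split prime with zero functional has \emph{trivial class}. A set of primes is \emph{rich} if it contains a prime of every class.

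By reciprocity and Lemma \ref{lLocal}(iv), we may choose a generator $\pi_\p$ of $\fP$ in the $S$-integers whose square classes above $S$ depend only on the class of $\p$. For the trivial class we take these square classes to be trivial. We write $p$ for the norm of $\pi_\p$ to $K$, and likewise $q$ for $\q$. The class $s_\p(T) := \mathrm{cores}_{k_\p/K}(\pi_\p \cup T)$, for $T \in V_\p$, is unramified outside $S \cup \{\p\}$ and satisfies $\partial_\p s_\p(T) = T$.

Let $t$ be $S$-trivial. For $I \subseteq P_t$ put $V_I := \bigoplus_{\p \in I} V_\p$, and define
$$
Y_t := \Big\{u \in V_{P_t} : \sum_\p e(\eta(\Frob_\p), u_\p) = 0 \text{ for all } \eta \in \Sel(E/K)\Big\}.
$$
A \emph{lift} of $u \in V_{P_t}$ is a global class $\xi$, unramified outside $S \cup P_t$, with $\partial_\p \xi = u_\p$ for $\p \in P_t$ and $\xi \in W_v(1)$ for $v \in S$. Apply reciprocity and Lemma \ref{lLocal}(iv) to $s(u) := \sum_\p s_\p(u_\p)$. We find that $u$ has a lift exactly when $u \in Y_t$, and that the lift is unique modulo $\Sel(E/K)$. For $u, u' \in Y_t$ and a lift $\xi$ of $u$, put
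$$
\rho_\p(\xi) := \big(\xi - \delta_t(\partial_\p \xi)\big)(\Frob_\p) \in V/V_\p^\perp, \qquad B_t(u, u') := \sum_{\p \in P_t} e(\rho_\p(\xi), u'_\p).
$$

\begin{lemma}
\label{lRadical}
The form $B_t$ is alternating. If $P_t$ is rich, then $(\partial_\p)_\p$ maps $\Sel(E^t/K)$ isomorphically onto the radical of $B_t$, and $\dim Y_t \equiv \dim \Sel(E/K) \bmod 2$.
\end{lemma}

\begin{proof}
We have $\theta_\p(\xi) = e(\rho_\p(\xi), u_\p)$ for $\p \in P_t$, and $\theta_v(\xi) = 0$ elsewhere. Hence $B_t(u, u) = 0$. By the definition of $Y_t$, the vector $u$ lies in the radical exactly when some lift has $\rho_\p(\xi) = 0$ for all $\p$, that is, when some lift lies in $\Sel(E^t/K)$. If $P_t$ is rich, a class that is unramified outside $S$ and trivial at $P_t$ is zero. This gives injectivity and $\codim Y_t = \dim \Sel(E/K)$. Finally, $P_t$ contains an even number of inert primes, by Hilbert reciprocity for $(\Delta, t)$.
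\end{proof}

For distinct $\p, \q \in P_t$, define $A_{\p\q} \in \F[G]$ by
$$
A_{\p\q} := \sum_{g \in G} [g\pi_\q, \fP] \, g \quad \text{if both are split}, \qquad A_{\p\q} := [q, \p] \quad \text{otherwise}.
$$
Then $e(s_\q(T)(\Frob_\p), T') = e(A_{\p\q} T, T')$ for $T \in V_\q$ and $T' \in V_\p$. Fix a basis $T_1, T_2$ of $V$. Put $A_{\p\p} := e(\rho_\p(s_\p(T_1)), T_2)$ for split $\p$, and $A_{\p\p} := 0$ for inert $\p$. For split $\p$, Lemma \ref{lLocal}(ii) gives
\begin{equation}
\label{eDiag}
A_{\p\p} = [t/p, \p] + (\text{a term independent of } t).
\end{equation}
A \emph{$G$-form} on $V_I$ is a form $\sum_{\p, \q} e(M_{\p\q} u_\q, u'_\p)$, where $M$ is a symmetric matrix over $\F[G]$ with diagonal entries in $\F$.

\begin{lemma}
\label{lCompare}
Let $t$ and $t'$ be $S$-trivial. Identify $I \subseteq P_t$ with a subset of $P_{t'}$ by a bijection that preserves classes, and fix an ordering of $I$. Then $Y_t \cap V_I = Y_{t'} \cap V_I$. On this space, $B_{t'} - B_t$ is the $G$-form with $M_{\p\q} = A'_{\p\q} - A_{\p\q}$ for $\q \leq \p$.
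\end{lemma}

\begin{proof}
The restriction of $s(u)$ to $S$ depends only on $u$ and the classes. So the lifts are $s(u) + \eta$, with the same $\eta$ for both twists, and the contributions of $\eta$ cancel. What remains is the difference of the two forms $\sum_\p e(\rho_\p(s(u)), u'_\p)$ on $V_I$. For $u = u'$ both equal $\sum_{v \in S} \theta_v(s(u))$, so the difference is alternating. It is therefore determined by the entries listed.
\end{proof}

For a subspace $X$ of an alternating space $Y$, let $\rad X$ be the radical of the restricted form, and put
$$
\df X := \dim \rad X - \codim X.
$$
Then $\df X \equiv \dim Y \bmod 2$. Enlarging $X$ by one dimension raises $\df X$ by at most $2$.

\begin{lemma}
\label{lDefect}
Let $t$ be $S$-trivial with $P_t$ rich, let $\ell$ be a line, and put $Z_\ell := Y_t \cap \ell^{P_t}$. Then
$$
\df Z_\ell \leq \tau(E^t, \ell) + 2 \dim \langle \Delta_\ell \rangle - \dim \langle \Delta \rangle.
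$$
\end{lemma}

\begin{proof}
Let $\ell = \langle T \rangle$, and let $\pr: H^1(K, V) \to K^\ast/K^{\ast 2}$ be induced by $e(\cdot, T)$. Its kernel is the image of $\iota: c \mapsto c \cup T$. We have $\ker \iota = \langle \Delta \rangle$ and $\pr \delta_t(T) = \Delta_\ell$. Let $U$ be the group of $S$-units modulo squares, and put $W_\ell := \bigoplus_{v \in S} \iota^{-1} W_v(1)$. The latter is the Kummer image for $\phi$, so $\tau(E, \ell) = \dim W_\ell - \dim U$. Let $h$ be the dimension of $\Sel(E/K) \cap \ker \pr$. Since $U = U^\perp$, we get
$$
\dim(U \cap W_\ell^\perp) = \dim(U \cap W_\ell) - \tau(E, \ell) = h + \dim \langle \Delta \rangle - \tau(E, \ell).
$$
By richness, the codimension of $Z_\ell$ in $Y_t$ is $\#\{\p \in P_t \text{ split}\} - h$.

Let $u = (x_\p T)_\p \in \rad Z_\ell$. Then $u$ has a lift $\xi$ with $e(\rho_\p(\xi), T) = 0$ for all $\p \in P_t$. This says that $\pr \xi \in U$ equals $\Delta_\ell^{x_\p}$ locally at each $\p$. By richness, $\pr \xi \in \langle \Delta_\ell \rangle$. So we have $\pr \xi = 1$ on a subspace of codimension at most $\dim \langle \Delta_\ell \rangle$. On this subspace, $(x_\p)$ is supported on $P' := \{\p \in P_t : [\Delta_\ell, \p] = 0\}$, and $\xi = \iota(c)$ with $c \in W_\ell$ at $S$. Reciprocity gives $\sum_{\p \in P'} x_\p [c', \p] = 0$ for all $c' \in U \cap W_\ell^\perp$. This equation is trivial only for $c' \in \langle \Delta_\ell \rangle$. Therefore
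$$
\dim \rad Z_\ell \leq \#P' - \dim(U \cap W_\ell^\perp) + 2 \dim \langle \Delta_\ell \rangle,
$$
and the lemma follows from \eqref{eTau}.
\end{proof}

\subsection{A Markov chain}
\begin{mydef}
A \emph{frame} is a finite alternating space $(Y, B)$ with a linear map $y: Y \to V^I$, where $I$ is a finite set. Put $R := \rad Y$, $R_0 := R \cap \ker y$ and $Y_\ell := y^{-1}(\ell^I)$. The \emph{excess} of the frame is $r := \dim R/R_0$. The frame is \emph{admissible} if $\df Y_\ell \leq \dim R_0$ for every line $\ell$. It is \emph{spread} if $R$ lies in no $Y_\ell$.
\end{mydef}

A vector $\sigma \in \F[G]^I$ defines a map $\sigma: Y \to V$ by $u \mapsto \sum_i \sigma_i y(u)_i$. For $d \in \F$, the \emph{extension} of the frame by $(\sigma, d)$ is $Y \oplus V$, with the map $y \oplus \mathrm{id}$ and the form
$$
B(u, u') + e(\sigma u, T') + e(\sigma u', T) + d \, e(T, T').
$$
An extension does not change $R_0$. It replaces $Y_\ell$ by the orthogonal sum $Y_\ell \oplus \ell$, so it does not change $\df Y_\ell$ either. Both invariants are also unchanged if we add to $B$ the pullback of a $G$-form under $y$.

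\begin{lemma}
\label{lChain}
Consider an admissible frame of excess $r$.
\begin{enumerate}
\item[(i)] For every $\sigma$ there is $d$ such that the extension has excess $r$ or $r - 2$.
\item[(ii)] If the frame is spread and $r \geq 2$, then for at least a quarter of all $\sigma$ both extensions have excess $r - 2$.
\item[(iii)] If the frame is not spread and $r \geq 1$, then for at least a quarter of all $\sigma$ both extensions are spread and have excess $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The new radical $R'$ consists of the pairs $(u, T)$ with
$$
B(u, \cdot) = e(\sigma(\cdot), T), \qquad \sigma u = dT.
$$
The first equation is soluble exactly when $T \perp \sigma(R)$, and it implies $e(\sigma u, T) = 0$. If $\sigma(R) = V$, then $R' = R \cap \ker \sigma$ and the excess drops by $2$. If $\sigma(R) = \langle T \rangle \neq 0$, we can adjust $u$ by $R$ to satisfy the second equation. So $R'$ contains a pair $(u, T)$ and the excess is unchanged. If $\sigma(R) = 0$, the first equation defines a linear map $T \mapsto \sigma u$ with $e(\sigma u, T) = 0$. This map is a scalar, and taking $d$ to be the other scalar gives $R' = R$. This proves (i).

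View $u \in Y$ as the linear map $\sigma \mapsto \sigma u$. In case (ii), there are $u, u' \in R$ that give independent maps whose images together span $V$. Let $(\alpha_1, \alpha_2)$ and $(\beta_1, \beta_2)$ be their coordinates, so that $e(\sigma u, \sigma u') = \alpha_1 \beta_2 + \alpha_2 \beta_1$. Suppose that this polynomial in $\sigma$ is zero. If $\alpha_1$ and $\alpha_2$ are independent, unique factorization makes the two maps dependent. Otherwise we may assume $\alpha_2 = 0$, and then $\beta_2 = 0$. Both are impossible. A non-zero quadratic form over $\F$ is non-zero on at least a quarter of the space, which gives (ii).

In case (iii), let $R \subseteq Y_\ell$ with $\ell = \langle T \rangle$. By admissibility,
$$
\dim Y_\ell^\perp = \codim Y_\ell + \dim R > \dim \rad Y_\ell.
$$
Choose $z \in Y_\ell^\perp$ outside $Y_\ell$. For at least a quarter of all $\sigma$ we have both $\sigma(R) = \ell$ and $e(\sigma z, T) = 1$. The pair $(u, T) \in R'$ then has $B(u, z) = 1$, so $u \notin Y_\ell$. Since $T$ lies in no other line, the extension is spread.
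\end{proof}

\subsection{Analytic tools}
Let $k$ be a number field and let $\varrho$ be the residue of its zeta function at $1$. Put $\Lambda(\fa) := \log |\fa|$ for prime ideals $\fa$, and $\Lambda(\fa) := 0$ otherwise.

\begin{theorem}[Kai \cite{Kai}]
\label{tKai}
Let $\fa$ be a non-zero ideal of $O_k$, and fix affine linear maps $\psi_1, \dots, \psi_s: \Z^m \to \fa$. Assume that each linear part has finite cokernel, also after restriction to the kernel of any other linear part. Then, uniformly for convex $\Omega \subseteq [-N, N]^m$,
$$
\sum_{x \in \Omega \cap \Z^m} \prod_{i = 1}^s \Lambda(\psi_i(x) \fa^{-1}) = \varrho^{-s} \, \mathrm{vol}(\Omega) \prod_p \beta_p + o(N^m).
$$
Here $\beta_p$ is $\prod_{\p \mid p} (1 - |\p|^{-1})^{-s}$ times the proportion of $x \bmod p$ for which all $\psi_i(x) \fa^{-1}$ are coprime to $p$.
\end{theorem}

We use the $U^3$-norm, the Gowers--Cauchy--Schwarz inequality and the generalized von Neumann theorem; see \cite{GT, Kai}. We need the last in the following form. Let $F_0, \dots, F_3$ be fixed, pairwise non-proportional linear forms on $K^2$, and let $g_0, \dots, g_3$ be bounded functions. If $\|g_0\|_{U^3} = o(1)$ on boxes of size $\asymp N$, then the sum of $\prod_j g_j(F_j(x))$ over the points of a fixed lattice coset in a convex set of size $O(N)$ is $o(N^{2n})$. We also need the underlying inequality.

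\begin{lemma}
\label{lCS}
Let $\Theta: \Z^m \to \R$ be supported on vectors of size $O(M)$, and let $X_1, \dots, X_s$ be finite sets of such vectors. Let $g_j: \Z^m \to [-1, 1]$ be invariant under translation by $X_j$. Then
$$
\Big|M^{-m} \sum_x \Theta(x) \prod_j g_j(x)\Big|^{2^s} \ll \mathop{\mathbb{E}}_{h_j^0, h_j^1 \in X_j} M^{-m} \sum_x \prod_{\bi \in \{0, 1\}^s} \Theta\big(x + h_1^{i_1} + \dots + h_s^{i_s}\big).
$$
\end{lemma}

\begin{proof}
Replace $x$ by $x + h_1 + \dots + h_s$ and average over $h_j \in X_j$. The factor $g_j$ does not depend on $h_j$. Apply Cauchy--Schwarz once for each $j$, and then H\"older's inequality in $x$.
\end{proof}

Call the primes with $j < \log |\fP| \leq j + 1$ the \emph{$j$-th shell}. A function $\chi$ on the primes of $k$ is \emph{$j$-bad} if the sum of $\chi(\fP)/|\fP|$ over this shell exceeds $j^{-20}$ in absolute value. We write $\mathrm{cond}(\chi)$ for the norm of the conductor of a character.

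\begin{lemma}
\label{lBad}
\begin{enumerate}
\item[(i)] There is $C_0$ such that, uniformly for functions $\chi_0$ bounded by $1$, the product $\chi_0 \chi$ is $j$-bad for only $O(j^{C_0})$ quadratic Hecke characters $\chi$ with $\mathrm{cond}(\chi) \leq \exp(3j)$.
\item[(ii)] Fix $C$. Consider the non-trivial quadratic Hecke characters $\chi$ that are $j$-bad for some $j \geq j_0$ with $\mathrm{cond}(\chi) \leq \exp(C \log^2 j)$. The sum of $\mathrm{cond}(\chi)^{-1/4}$ over them tends to $0$ as $j_0 \to \infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x := \exp(j + 1)$. A non-principal character of modulus $\fc$ has partial sums $O(|\fc|^{O(1)} y^{1 - 1/[k : \Q]})$ over the ideals of norm at most $y$. By duality, for a large fixed integer $m$ and bounded coefficients $c_\fa$, we get
$$
\sum_{\mathrm{cond}(\chi) \leq x^3} \Big|\sum_{|\fa| \leq x^m} c_\fa \chi(\fa)\Big|^2 \ll x^{2m}.
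$$
Applying this to the $m$-th power of the sum over the shell gives (i) with $C_0 = 40m$.

In (ii), the prime number theorem for Hecke characters \cite[Chapter 5]{IK} shows that $L(s, \chi)$ has a real zero $1 - O(j^{-1} \log j)$. For large $j_0$, this zero exceeds $1 - c/\log(2 \, \mathrm{cond}(\chi))$ with $c$ as small as we like. By the Landau--Page theorem \cite{Wei}, at most one such character has its conductor in any dyadic interval. So the sum converges. Each fixed character is $j$-bad for only finitely many $j$, which gives (ii).
\end{proof}

\section{Additive combinatorics}
\label{sMain}
\subsection{Reduction steps}
\begin{mydef}
We call $E$ \emph{auxiliary} if
\begin{enumerate}
\item[$(K1)$] $E$ is reduced;
\item[$(K2)$] $\Sel(E/K) = \delta_1(V^G) \oplus \langle \xi_0 \rangle$ for some class $\xi_0$;
\item[$(K3)$] there is a set $P_0$ of odd primes, at each of which $E$ is a ramified quadratic twist of a curve with good reduction, such that no line contains all $\partial_\p \xi_0 - \partial_\q \xi_0$ with $\p, \q \in P_0$.
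\end{enumerate}
\end{mydef}

\begin{theorem}
\label{tAux}
Every reduced curve of root number $-1$ has an auxiliary quadratic twist.
\end{theorem}

We prove this in Subsection \ref{ssAux}. Twisting $E$ or changing its model only reparametrizes the family $E^{f(x)}$ by an affine map of $x$. By Lemma \ref{lReduced} and Theorem \ref{tAux}, it therefore suffices to prove Theorem \ref{tMain} with $E_1 = E$ for an auxiliary curve $E$. We fix such a curve and a set $S$ for it; note that $P_0 \subseteq S$. We fix a sufficiently small $\epsilon > 0$, let $N \to \infty$, and put $Q := \exp(\sqrt{\log N})$.

Define $L_0 := b$ and $L_T := a - x(T) b$ for $0 \neq T \in V$, and put
$$
t = t(a, b) := \prod_{T \in V} L_T = b^4 f(a/b).
$$
The curve $E^t: ty^2 = f(x)$ has the point $(a/b, b^{-2})$. Let $\xi_{a, b}$ be its Kummer class. Its image under $e(\cdot, T)$ is the square class of $t L_0 L_T$ in $K(T)$.

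For each $v \in S$, choose a point of $E(K_v)$ outside $V$ with Kummer class $\xi_0$. Choose $a_0, b_0 \in O_K$ with $a_0/b_0$ close to the $x$-coordinates of these points. Let $\mathfrak{f}$ be a high power of the product of the finite primes in $S$, and let $\Omega$ be a small ball around $(a_0, b_0)$ in $(K \otimes \R)^2$. Put
$$
\cR := \{(a, b) \in O_K^2 \cap N\Omega : (a, b) \equiv (a_0, b_0) \bmod \mathfrak{f}\}.
$$
On $\cR$, the valuations and square classes of the $L_T$ above $S$ are constant, and their archimedean absolute values are $\asymp N$. In particular, $t$ is $S$-trivial and $\xi_{a, b}$ agrees with $\xi_0$ at every place of $S$.

\begin{mydef}
A pair $(a, b) \in \cR$ is \emph{suitable} if
\begin{enumerate}
\item[$(P1)$] $t$ is squarefree as an $S$-integer;
\item[$(P2)$] in the $S$-integers of $K(T)$, each $L_T$ generates an ideal $\m_T \q_T$ with $|\m_T| \leq N^\epsilon$ and $\q_T$ prime;
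\item[$(P3)$] if $K' \neq K$, the two primes $\q_T$ with $T \in V^G$ are inert.
\end{enumerate}
\end{mydef}

\begin{theorem}
\label{tSuitable}
There are $\gg N^{2n}$ suitable pairs.
\end{theorem}

Let $(a, b)$ be suitable. The primes of $K$ below the $\q_T$ are \emph{large}, and the other primes of $P_t$ are \emph{small}. The \emph{label} of $\p \in P_t$ is the unique $T_\p \in V_\p$ such that $L_{T_\p}$ vanishes modulo $\p$. The formula for $\xi_{a, b}$ shows that $\partial_\p \xi_{a, b} = T_\p$. If $K' \neq K$, we fix $T_\ast \in V \setminus V^G$ and take $\q_{T_\ast}$ as the chosen prime above the large split prime. A small prime is \emph{special} if it has label $0$ and trivial class.

Let $I$ consist of $\q_0$ followed by the small primes in order of increasing norm, with ties broken by a fixed rule. Put
$$
\cG := \{(\varphi T_\p + T)_{\p \in P_t} : \varphi \in \mathrm{End}_G(V), \ T \in V^G\}.
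$$
This space has dimension $6$ if $K' = K$ and dimension $3$ otherwise. It projects isomorphically onto the sum of the $V_\p$ over the large primes other than $\q_0$. Indeed, the dimensions agree, and if $\varphi T' = T$ for all $T' \neq 0$ then $T = 0$ and $\varphi = 0$. Hence $V_{P_t} = \cG \oplus V_I$. Let $y$ be the projection to $V_I$. We call $(Y_t, B_t, y)$ the frame of $(a, b)$.

\begin{lemma}
\label{lFrame}
\begin{enumerate}
\item[(i)] We have $\cG \subseteq Y_t$. For special $\p$ we have $V_\p \subseteq Y_t$ and $B_t(\cG, V_\p) = 0$.
\item[(ii)] Suppose that the small primes of two suitable pairs correspond under a bijection that preserves labels and classes. Then the two frames agree, except that the forms differ by the pullback under $y$ of the $G$-form in Lemma \ref{lCompare}.
\item[(iii)] Suppose that the small primes of label $0$ form a rich set. If $K' \neq K$, suppose also that $\tau(E^t, V^G) \leq 0$. Then the frame is admissible, its excess is even, and $\dim R_0 = \dim V^G + 1$.
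\end{enumerate}
\end{lemma}

\begin{proof}
The constant vector $T \in V^G$ has the lift $\delta_t(T)$, so it lies in the radical. The vector $u_\varphi := (\varphi T_\p)_\p$ has the lift $\varphi \xi_{a, b} + \varphi \xi_0$, which is trivial at $S$. Locally at $\p \in P_t$ we have $\xi_{a, b} = \delta_t(T_\p)$. So Lemma \ref{lLocal}(ii) gives
\begin{equation}
\label{eGeneric}
\rho_\p(\varphi \xi_{a, b} + \varphi \xi_0) = \big(\varphi \xi_0 + \varphi \delta_1(T_\p) + \delta_1(\varphi T_\p)\big)(\Frob_\p).
\end{equation}
This depends only on the label and class of $\p$, and it vanishes for special $\p$. This proves (i). By reciprocity, the classes of the large primes are determined by the labels and classes of the small primes. So (ii) follows from \eqref{eGeneric} and Lemma \ref{lCompare}.

For (iii), suppose that $u_\varphi \in R$. Applying \eqref{eGeneric} at the primes of label $0$ and using richness, we find $\varphi \xi_0 \in \Sel(E/K)$. Thus $(\varphi - c) \xi_0 \in \delta_1(V^G)$ for some $c \in \F$. Then $\varphi - c$ kills all the differences in $(K3)$, so $\varphi = c$. Conversely, $u_1$ lies in $R$ because $\xi_{a, b}$ is a Selmer class. Hence $\dim R_0 = \dim V^G + 1$, and the excess is even by Lemma \ref{lRadical}.

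It remains to bound $\df Y_\ell$. Suppose that $K' \neq K$, so that $\ell = V^G$. Then $Z_\ell$ has codimension $1$ in $Y_\ell = Z_\ell + \cG$. Lemma \ref{lDefect} gives $\df Y_\ell \leq 3$. This number is even, so it is at most $2 = \dim R_0$.

Suppose that $K' = K$. By $(K3)$, for any $T \in V$ a suitable sum of the valuations at $P_0$ is a functional on the $S$-units that sends $\delta_1(V)$ to $0$ and $\xi_0$ to $T$. A single such valuation maps $\delta_1(V)$ onto $V$. In particular, the image of $\Sel(E/K)$ in $H^1(K, V/\ell)$ has dimension at least $2$. With $m := \#P_t$, we get
$$
\dim Y_t = 2m - 3, \qquad \dim Y_\ell \leq 6 + (m - 3) - 2 = m + 1.
$$
Now let $T$ generate $\ell$, and let $\p$ be a small prime of label $0$ whose class is the functional above. Then $T \in V_\p$ lies in $Y_\ell$. By \eqref{eGeneric} it pairs non-trivially with $u_\varphi$ whenever $\varphi T \notin \ell$. So $B_t$ has rank at least $2$ on $Y_\ell$, and $\df Y_\ell \leq 2(m + 1) - (2m - 3) - 2 = 3$.
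\end{proof}

For a small prime $\p$, define
$$
\lambda_\p := \begin{cases} [a, \p] & \text{if } T_\p = 0, \\ [b, \p] & \text{otherwise,} \end{cases} \qquad \mu_\p := [L_{T_\p}/p, \p].
$$
If $K' = K$, put also $\kappa := [a, \q_0]$. The \emph{record} of a suitable pair consists of its labelled small primes together with these symbols. Let $\p$ be small and split. Up to terms that depend only on the labelled small primes, \eqref{eDiag} and the factorization of $b$ give
\begin{equation}
\label{eBits}
A_{\p\p} = \lambda_\p + \mu_\p, \qquad A_{\p\q_0} = \begin{cases} \mu_\p & \text{if } T_\p = 0, \\ \lambda_\p & \text{otherwise.} \end{cases}
\end{equation}
If $K' = K$, reciprocity shows that $A_{\q_0\q_0} + \kappa$ is determined by the labelled small primes and the $\mu_\p$. Entries between two inert primes do not affect a $G$-form. By Lemma \ref{lFrame}(ii), the record therefore determines the frame. Moreover, changing $\lambda_\p$ at a special prime $\p$ adds $e(y(u)_\p, y(u')_\p)$ to the form and has no other effect.

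\begin{mydef}
A suitable pair is \emph{$J$-correctable} if
\begin{enumerate}
\item[$(C1)$] its small primes of label $0$ form a rich set and include at least $J$ special primes of norm at least $Q$; let $\p_1, \dots, \p_J$ be the last $J$ of these;
\item[$(C2)$] if $K' \neq K$, then $\m_{T_\ast}$ is divisible by a principal prime of $O_{K'}$ of norm at least $Q$;
\item[$(C3)$] for some $d \in \F^J$, the form $B_t(u, u') + \sum_i d_i e(y(u)_{\p_i}, y(u')_{\p_i})$ has a radical of dimension $\dim V^G + 1$.
\end{enumerate}
We call $\lambda_{\p_1}, \dots, \lambda_{\p_J}$ the \emph{switches}.
\end{mydef}

\begin{theorem}
\label{tCorrect}
For every $\eta > 0$ there is $J$ such that, for large $N$, all but $\eta N^{2n}$ suitable pairs are $J$-correctable.
\end{theorem}

\begin{theorem}
\label{tSwitch}
Fix $J$, and let $\mathcal{C}$ be the set of $J$-correctable pairs. Then at least $2^{-J} \#\mathcal{C} - o(N^{2n})$ of them satisfy $\dim \Sel(E^t/K) = \dim V^G + 1$.
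\end{theorem}

\begin{proof}[Proof of Theorem \ref{tMain}]
Theorems \ref{tSuitable}, \ref{tCorrect} and \ref{tSwitch} give $\gg N^{2n}$ suitable pairs with $\dim \Sel(E^t/K) = \dim V^G + 1$. The labels are not constant, so $\delta_t(V^G)$ and $\xi_{a, b}$ already span a space of this dimension. Hence $\rk E^t(K) = 1$ and $\Sha(E^t/K)[2] = 0$.

The elements $a$ and $b$ are coprime outside $S$, so $x = a/b$ determines the ideal $(b)$. All conjugates of $b$ have size $\asymp N$, so each $x$ comes from $O(1)$ pairs. Finally, $H(x) \ll N^n$, and by Schanuel's theorem $K$ has $O(N^{2n})$ elements of such height.
\end{proof}

\subsection{Counting suitable pairs}
\begin{lemma}
\label{lUniform}
Let $k \in \{K, K'\}$, and let $\chi$ be either zero or a non-trivial quadratic Hecke character of $k$. For non-zero $c \in O_k$, put
$$
\nu(c) := \frac{1}{\epsilon \log N} \sum_{\m \mid c, \ |\m| \leq N^\epsilon} \Lambda(c\m^{-1}) \big(1 - \chi(c\m^{-1})\big),
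$$
and put $\nu(0) := 0$. On a box of size $\asymp N$ about the origin, $\nu$ is bounded and $\|\nu - 1\|_{U^3} = o(1)$.
\end{lemma}

\begin{proof}
Boundedness follows from $\sum_{\q \mid c} \log |\q| \ll \log N$. Let $W$ be the product of the rational primes up to a large number $w$. Let $\Lambda_w$ equal $c_w := \varrho^{-1} \prod_{\p \mid W} (1 - |\p|^{-1})^{-1}$ on the ideals coprime to $W$, and $0$ elsewhere. Define $\nu_w$ like $\nu$, with $\Lambda_w$ in place of $\Lambda$. Call a quantity \emph{negligible} if it tends to $0$ when first $N \to \infty$ and then $w \to \infty$.

For a fixed ideal $\fa$, the function $c \mapsto (\Lambda - \Lambda_w)(c\fa^{-1})$ on $\fa$ has negligible $U^3$-norm. Indeed, expand the eighth power of the norm and apply Theorem \ref{tKai} in residue classes modulo $W$. All terms have the same local factors at $p \leq w$, and the other factors are $1 + O(p^{-2})$. The same holds after restriction to a convex set and multiplication by $1 - \chi(c\fa^{-1})$, which depends only on signs and on a fixed modulus.

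Let $g$ be $\nu - 1$ restricted to the box. Then $\|g\|_{U^3}^8$ is a normalized sum of
$$
g(c) \prod_{\bi \in \{0, 1\}^3, \ \bi \neq 0} g(c + \bi \cdot h)
$$
over $c \in O_k$ and $h \in O_k^3$. We replace $\nu$ by $\nu_w$ in the first factor. To bound the error for one $\m$, write $\m = m\fa$, where $\fa$ lies in a fixed finite set and the conjugates of $m$ have comparable size. Split $h$ into cosets of $\m \times \m \times \m$ and divide by $m$. The Gowers--Cauchy--Schwarz inequality and the previous paragraph bound the error by a negligible multiple of $(|\m| \log N)^{-1}$. So the total error is negligible. By Gowers--Cauchy--Schwarz again, it remains to show that $\|\nu_w - 1\|_{U^3}$ is negligible.

It suffices to prove that $\prod_{\bi \in X} \nu_w(c + \bi \cdot h)$ has mean $1 + O(1/w) + o(1)$ for each $X \subseteq \{0, 1\}^3$. Expand the product, and write $\m_\bi = \mathfrak{s}_\bi \fn_\bi$ with $\mathfrak{s}_\bi \mid W^\infty$ and $\fn_\bi$ coprime to $W$. The conditions are that $\mathfrak{s}_\bi$ is the full $W$-part of $c + \bi \cdot h$ and that $\fn_\bi \mid c + \bi \cdot h$. All moduli have norm $N^{O(\epsilon)}$, so we may compute with local densities. The conditions on the $\fn_\bi$ have density $\prod_\bi |\fn_\bi|^{-1}$ if these ideals are pairwise coprime. Any two vertices of the cube are independent, so the other tuples cause an error $O(\sum_{\p \nmid W} |\p|^{-2}) = O(1/w)$. For fixed $\mathfrak{s}_\bi$, the sum of $c_w/|\fn_\bi|$ is asymptotic to $\epsilon \log N$, while the sum twisted by $\chi(\fn_\bi)$ is $O_w(1)$. The densities of the possible $W$-parts add up to $1$, so the claim follows by dominated convergence.
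\end{proof}

\begin{proof}[Proof of Theorem \ref{tSuitable}]
Take one $T$ from each $G$-orbit in $V$, and let $\nu_T$ be the weight of Lemma \ref{lUniform} for $K(T)$. Here $\chi$ is the character of $K'/K$ if $K(T) \neq K'$, and $\chi = 0$ otherwise. Restrict $\cR$ to a fixed coset $\cR'$ on which $t$ has no prime factor outside $S$ of norm at most $z_0$. Then $(P1)$ fails for a proportion $O(1/z_0) + o(1)$ of $\cR'$. The weight $\prod_T \nu_T(L_T)$ is bounded independently of $z_0$, and $(P2)$ and $(P3)$ hold on its support. Taking $z_0$ large, it suffices to show that its mean on $\cR'$ is $1 + o(1)$. If $K' = K$, this follows from the generalized von Neumann theorem.

Suppose that $K' \neq K$, and identify $(a, b)$ with $z := L_{T_\ast} \in O_{K'}$. Write $\nu$ and $\nu'$ for the weights on $O_K$ and $O_{K'}$. Let $g(z)$ be $\nu(a) \nu(b) - 1$ on $\cR'$ and $0$ elsewhere. By Lemma \ref{lUniform}, $\nu'$ has mean $1 + o(1)$ on $\cR'$. So we must show that $\sum_z \nu'(z) g(z) = o(N^{2n})$.

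Choose a finite set of prime elements $\gamma \in O_{K'}$ above distinct split primes, each with conjugates of comparable size. We may make $s := \sum_\gamma |(\gamma)|^{-1}$ as large as we like. For fixed $\gamma$, the mean of $|\nu'(\gamma z) - \nu'(z)|$ is $O_\gamma(1/\log N)$. So the Tur\'an--Kubilius inequality gives
$$
\sum_z \nu'(z) g(z) = \frac{1}{s} \sum_z \nu'(z) \sum_\gamma g(\gamma z) + O(s^{-1/2} N^{2n}).
$$
We apply Cauchy--Schwarz in $z$. For $\gamma \neq \gamma'$, the $K$-linear forms
\begin{equation}
\label{eFour}
b(\gamma z), \quad a(\gamma z), \quad b(\gamma' z), \quad a(\gamma' z)
\end{equation}
are pairwise non-proportional. Otherwise $\gamma/\gamma'$ would be an element of $K^\ast$ times a power of the $S$-unit $x(T_\ast)$, which its valuations forbid. Hence $\sum_z g(\gamma z) g(\gamma' z) = o(N^{2n})$ by the generalized von Neumann theorem. The diagonal terms add up to $O(sN^{2n})$. So our sum is $O(s^{-1/2} N^{2n})$ for large $N$, and we let $s \to \infty$.
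\end{proof}

\subsection{Most pairs are correctable}
\begin{proof}[Proof of Theorem \ref{tCorrect}]
We pass to a model with independent primes, show that the symbols in this model are close to uniform, and then run the Markov chain.

\subsubsection*{A random model}
Consider the primes $\p \notin S$ with $\log |\p| \leq \lceil \epsilon \log N \rceil$. Independently for each of them, omit $\p$ with relative weight $1$, or select it with label $T \in V_\p$ with relative weight $|\p|^{-1} + C|\p|^{-2}$ for each $T$. Here $C$ is a large constant. Give each selected prime uniformly random $\lambda_\p$ and $\mu_\p$. If it is split, choose $\fP$ uniformly as well; correctability does not depend on this choice. The total weight is $\asymp (\log N)^{|V/G|}$, where $|V/G|$ is the number of orbits.

Prescribing the label and both symbols at $\p$ leaves $\frac{1}{4} |\p| (|\p| - 1)^2$ classes for $(a, b)$ modulo $\p^2$. At every other prime of norm at most $N^\epsilon$, a proportion $|V_\p|/|\p| + O(|\p|^{-2})$ of the classes is excluded. By Selberg's upper bound sieve, the number of suitable pairs with given labelled small primes and given $\lambda_\p, \mu_\p$ is $O(N^{2n})$ times the probability of this outcome. It therefore suffices to show that the outcomes of non-correctable pairs have arbitrarily small probability when $J$ is large.

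\subsubsection*{Equidistribution of symbols}
We claim that, with probability tending to $1$ as $j_0 \to \infty$, the following hold for all $j \geq j_0$.
\begin{enumerate}
\item[(a)] At most one prime is selected in the $j$-th shell, and at most $10 \log j$ in the earlier shells.
\item[(b)] For $k \in \{K, K'\}$, no non-trivial quadratic character of $k$ that is ramified only above $S$ and the primes selected in earlier shells is $j$-bad.
\end{enumerate}
For a given $j$, part (a) fails with probability $O(j^{-2})$, by the prime ideal theorem and Chernoff's bound. When it holds, there are $O(j^{14})$ characters in (b). Put $C_1 := C_0 + 16$.

First consider characters ramified above a selected prime $\q$ with $|\q| > j^{C_1}$. Write such a character as $\chi_0 \chi$, where $\chi$ is ramified only above $S \cup \{\q\}$ and $\chi_0$ comes from the other selected primes. For each $\chi_0$, Lemma \ref{lBad}(i) leaves $O(j^{C_0})$ possible primes $\q$, and each is selected with probability $O(j^{-C_1})$. By independence, the total probability of failure is $O(j^{-2})$.

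The remaining characters have $\mathrm{cond}(\chi) \leq \exp(O(\log^2 j))$. A given character occurs in (b) with probability $O(\mathrm{cond}(\chi)^{-1/4})$. So Lemma \ref{lBad}(ii) completes the proof of the claim.

Now reveal the shells one at a time. Suppose that the earlier shells are as in (a) and (b), and that one prime $\p$ is selected in shell $j$. Use orthogonality of the characters of $K'$ if $\p$ is split, and of $K$ if $\p$ is inert. Given the label and class of $\p$, the symbols $A_{\p\q}$ with earlier small $\q$ are then uniform up to $O(j^{-2})$ in total variation. These errors are summable.

Fix a large $j_0$, and let $I_0$ consist of $\q_0$ and the selected primes in the shells before $j_0$. Condition on the shells, labels and classes of all selected primes. By the above and \eqref{eBits}, at an arbitrarily small cost in total variation we may assume that the entries $A_{\p\q}$ with $\q \leq \p$ and $\p \notin I_0$ are independent and uniform. Here we ignore entries that do not affect the form. From now on, implied constants may depend on $j_0$ but not on $J$.

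\subsubsection*{Bounding the radical}
For fixed $J$, conditions $(C1)$ and $(C2)$ hold with probability $1 - o(1)$, by Chebotarev's theorem. So does the condition on $\tau$ in Lemma \ref{lFrame}(iii). Indeed, it is automatic if $\Delta_\ell = \Delta$. Otherwise $\Delta$ and $\Delta_\ell$ are independent, and \eqref{eTau} has mean $-\frac{1}{2} \log \log N + O(1)$ and variance $O(\log \log N)$.

We may assume that some suitable pair has the given labels and classes. Let $(Y, B, y)$ be its frame. By Lemma \ref{lFrame}(ii), we must study $B$ plus the pullback of a $G$-form $M$ whose entries outside $I_0 \times I_0$ are uniformly random. The other entries have $O(1)$ possible values. We fix them and take a union bound at the end. All these frames are admissible and have even excess.

Let $Y^0$ be the subspace on which $y$ vanishes at $\p_1, \dots, \p_J$. By Lemma \ref{lFrame}(i), the frame $Y$ arises from the frame $Y^0$ by $J$ extensions. The vectors $\sigma$ of these extensions are uniform, and they are independent of each other and of the form on $Y^0$. We claim that the dimension of $\rad Y^0$ has bounded expectation.

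Put $I' := I \setminus (I_0 \cup \{\p_1, \dots, \p_J\})$ and $X := Y \cap V_{I'}$. The space $X$ has bounded codimension in both $Y^0$ and $V_{I'}$, so it suffices to bound the expected size of $\rad X$. Let $0 \neq u \in X$, and let $V(u)$ be the $G$-module generated by its coordinates. Two coordinates suffice to generate it. At all other indices $\p$, the vectors $(Mu)_\p$ are independent and uniform in $V(u)$.

If $V(u) = V$, it follows that $u \in \rad X$ with probability $O(1/\#X)$. If $V(u)$ is a line $\ell$, the probability is $O(2^{-m})$, where $m$ is the number of split primes in $I'$. In this case $u$ must also lie in $\rad(X \cap \ell^{I'})$. This space does not depend on $M$. By admissibility of $Y^0$, its dimension is at most
$$
\dim \rad Y^0_\ell + O(1) \leq \codim Y^0_\ell + O(1) \leq m + O(1).
$$
Summing over $u$ proves the claim.

\subsubsection*{Running the chain}
Perform the $J$ extensions in turn, each time choosing $d$ as in Lemma \ref{lChain}(i). The excess stays even and never increases. While it is positive, parts (ii) and (iii) of that lemma show that it drops within the next two steps with probability at least $1/16$. Its initial expectation is bounded. So it reaches $0$ with probability tending to $1$ as $J \to \infty$, uniformly in $N$. This is $(C3)$.
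\end{proof}

\subsection{Equidistribution of the switches}
We first prove the character sum estimate that we need. Its setting is as follows.
\begin{itemize}
\item $F_0, \dots, F_3$ are pairwise non-proportional binary linear forms, and $D$ is a binary form of degree at most $7$ not divisible by $F_0$. Their coefficients lie in $O_K$ and have size $N^{O(\epsilon)}$.
\item $\fc$ is an ideal of norm $N^{O(\epsilon)}$. The form $D$ is non-zero modulo every prime not dividing $\fc$, and $F_0$ is non-zero modulo every prime of norm at least $Q$.
\item To certain non-zero values of $F_0$ we attach pairwise coprime divisors $\p$, $\q$ and $\fb$ of that value. Here $\p$ is prime, $|\p| \geq Q$ and $|\p\fb| \leq N^\epsilon$. Either $\q = (1)$ throughout, or each $\q$ is an odd prime and the forms have bounded coefficients.
\item $N^{1/2} \leq M \ll N$, and $\Psi: O_K^2 \to \R$ vanishes unless $x$ lies in a given convex set of vectors of size $O(M)$ and $F_0(x)$ is one of these values. In that case
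\begin{equation}
\label{ePsi}
\Psi(x) = \left(\frac{F_1(x)}{\p\q}\right) \sum_{\m \mid D(x)} \Phi\big(F_0(x), \m, x \bmod \fb\fc\m^2\big).
\end{equation}
Here $\m$ is squarefree, coprime to $\fc$ and of norm at most $N^{8\epsilon}$. We assume that $|\Phi| \ll O(1)^{\omega(\m)}$, where $\omega$ counts prime factors.
\end{itemize}

\begin{lemma}
\label{lKey}
There is $c > 0$ such that, for all functions $g_1, g_2, g_3: O_K \to [-1, 1]$,
$$
\sum_x \Psi(x) \prod_{j = 1}^3 g_j(F_j(x)) \ll M^{2n} Q^{-c}.
$$
\end{lemma}

\begin{proof}
Since $\epsilon$ is small, expanding the power and counting in residue classes gives
\begin{equation}
\label{eMoment}
\sum_{x = O(M)} \Big(\sum_{\m \mid D(x)} O(1)^{\omega(\m)}\Big)^{2^{12}} \ll M^{2n} (\log N)^{O(1)}.
\end{equation}
Let $v_j$ be the vector in $\ker F_j$ formed from the coefficients of $F_j$. Apply Lemma \ref{lCS}, where $X_j$ consists of the multiples of $v_j$ by elements of $O_K$ of size at most $M^{1/2}$, for $j = 1, 2, 3$. This removes the $g_j$ and leaves a product of eight translates $\Psi(x + h_\bi)$. Next replace $x$ by $x + zv_0$, and average over $z \in O_K$ in a box of size $M/\|v_0\|$. The values $F_0(x + h_\bi + zv_0)$ do not depend on $z$. So neither do the associated ideals $\p_\bi$, $\q_\bi$ and $\fb_\bi$.

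By Minkowski's theorem, there is a non-zero $r_\bi \in \q_\bi$ of size $O(|\q_\bi|^{1/n})$; we take $r_\bi = 1$ if $\q_\bi = (1)$. The ideal $r_\bi \q_\bi^{-1}$ has bounded norm. Since $\p_\bi \q_\bi$ divides a value of $F_0$, the size of $r_\bi$ is $O(MQ^{-1/n})$. The symbol modulo $\q_\bi$ is invariant under $z \mapsto z + r_\bi$. Put $Q_1 := Q^{1/(2n)}$. Apply Lemma \ref{lCS} in the variable $z$, with the eight sets $\{m r_\bi : m \in \Z, \ 1 \leq m \leq Q_1\}$. This removes the symbols modulo the $\q_\bi$.

Let $\Psi'$ be $\Psi$ without the symbol modulo $\q$. By H\"older's inequality, it now suffices to save a power of $Q$ in the mean, over $x$ and all the shifts, of
\begin{equation}
\label{eProduct}
\Big|\mathop{\mathbb{E}}_z \prod_{\bi \in \{0, 1\}^3} \prod_{l = 1}^{256} \Psi'\big(x + h_\bi + (z + z_l) v_0\big)\Big|.
\end{equation}
Here the $z_l$ are the new shifts. The variable $z$ is restricted to a convex subset of its box, and we normalize by the whole box. Write $\p$ for $\p_\bi$ at $\bi = 0$. Each of the following events has probability $O(Q_1^{-1} \log N)$ outside the earlier ones.
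\begin{enumerate}
\item[(1)] $\p$ divides $\fc D(v_0) F_0(v_1) F_0(v_2) F_0(v_3)$. There are $O(\log N)$ such primes, and $\p$ divides $F_0(x + h_0)$.
\item[(2)] $\p$ divides $F_0(x + h_\bi)$ for some $\bi \neq 0$. Indeed, $\p$ depends only on $x + h_0$, and $h_\bi$ involves an independent shift.
\item[(3)] Two of the $z_l$ are congruent modulo $\p$. Indeed, the $r_\bi$ are units at $\p$, and the residue characteristic exceeds $Q_1$.
\item[(4)] $\p$ divides the value of $D$ at one of the $2^{11}$ points. This restricts $z$ to $O(1)$ classes modulo $\p$.
\end{enumerate}
By Cauchy--Schwarz and \eqref{eMoment}, we may discard the events (1), (2) and (3). For the same reason, (4) allows us to delete all terms with $\p \mid \m$.

Now expand the product in \eqref{eProduct}. On a convex set of $z$, each term is a function whose period is coprime to $\p$ and has norm $N^{O(\epsilon)}$, multiplied by
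$$
\prod_{l = 1}^{256} \left(\frac{F_1(x + h_0) + (z + z_l) F_1(v_0)}{\p}\right).
$$
Here $F_1(v_0) = \pm F_0(v_1)$ is a unit at $\p$, and the roots are distinct. By Weil's bound, this product has mean $O(|\p|^{-1/2})$ modulo $\p$. Apply the Chinese remainder theorem to each term, and sum the absolute values using \eqref{eMoment}. The mean of \eqref{eProduct} is then $O(Q^{-1/2} (\log N)^{O(1)} + N^{O(\epsilon)}/M)$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tSwitch}]
Call the record without the switches the \emph{partial record}. Correctability depends only on the partial record. For each correctable partial record, $(C3)$ provides a value of the switches for which the Selmer group has dimension $\dim V^G + 1$. We detect this value with characters of $\F^J$. The trivial character contributes $2^{-J} \#\mathcal{C}$. It remains to prove that
\begin{equation}
\label{eGoal}
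\sum_{(a, b) \in \mathcal{C}} \alpha(a, b) \prod_{i \in X} \left(\frac{a}{\p_i}\right) = o(N^{2n})
\end{equation}
whenever $\emptyset \neq X \subseteq \{1, \dots, J\}$ and $\alpha = \pm 1$ depends only on the partial record. We may ignore the pairs where $a$ and $b$ share a prime of norm above $N^\epsilon$.

Take $F_0 = b$ and $F_1 = a$. Put $\p := \p_i$ for one $i \in X$, and $\fb := \m_0/\p$. Fix the number $m_T$ of prime factors of each $\m_T$; there are $(\log N)^{O(1)}$ choices. Given that $\m_T$ divides $L_T$, the cofactor is prime exactly when $L_T$ has $m_T + 1$ prime factors outside $S$, counted with multiplicity. This is a condition on $L_T$ alone, and so is $(P3)$.

Let $\m$ be the product of the small primes of non-zero label. Apart from $\kappa$, the partial record is determined by $b$, the labelled primes of $\m$, and $(a, b) \bmod \fb\m^2$. A function of $\kappa$ is a linear combination of $1$ and $(\frac{a}{\q_0})$. So \eqref{eGoal} splits into sums of a function \eqref{ePsi}, with $D = t/b$ and $\fc = \mathfrak{f}$, against bounded functions of the $L_T$ with $T \neq 0$. If $K' = K$, Lemma \ref{lKey} finishes the proof.

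Suppose that $K' \neq K$. There is no $\kappa$, so $\q = (1)$. Let $(\gamma)$ be the last principal prime factor of $\m_{T_\ast}$, where the conjugates of $\gamma$ have comparable size. Split $\Psi = \sum_\gamma \Psi_\gamma$ accordingly. By $(C2)$, we may restrict to $\Gamma \leq |(\gamma)| < 2\Gamma$ with $Q \leq \Gamma \leq N^\epsilon$. Write $L_{T_\ast} = \gamma z$, so that $z \in O_{K'}$ has size $O(M)$ with $M^{2n} = N^{2n}/\Gamma$. The condition on $L_{T_\ast}$ says that $z$ has $m_{T_\ast}$ prime factors outside $S$, and this does not involve $\gamma$. By Cauchy--Schwarz, the square of our sum is
$$
\ll M^{2n} \sum_{\gamma, \gamma'} \Big|\sum_z g(a(\gamma z)) \, g(a(\gamma' z)) \, \Psi_\gamma(\gamma z) \, \Psi_{\gamma'}(\gamma' z)\Big|,
$$
where $g$ is bounded. For the $O(\Gamma)$ pairs $\gamma, \gamma'$ above the same prime of $K$, the inner sum is $O(M^{2n} (\log N)^{O(1)})$, as in \eqref{eMoment}.

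For the other pairs, take $F_0, \dots, F_3$ to be the forms \eqref{eFour}, after clearing a fixed denominator. Write $\Psi_{\gamma'}(\gamma' z)$ as a sum over its ideal $\m_0$ as well. It becomes a bounded function of $b(\gamma' z)$ times a sum over divisors $\m'$ of $t(\gamma' z)$, with coefficients that are periodic modulo $\mathfrak{f} \m'^2$. We absorb this sum into \eqref{ePsi}. For this we take $D := (t/b)(\gamma z) \cdot t(\gamma' z)$, and we include in $\fc$ the fixed denominator and the squares of the primes below $\gamma$ and $\gamma'$. By Lemma \ref{lKey}, the inner sum is $O(M^{2n} Q^{-c})$. So the square of our sum is $O(N^{4n} (Q^{-c} + Q^{-1} (\log N)^{O(1)}))$, and \eqref{eGoal} follows.
\end{proof}

\subsection{Construction of an auxiliary twist}
\label{ssAux}
\begin{proof}[Proof of Theorem \ref{tAux}]
Let $E$ be reduced with root number $-1$. We use Dirichlet's theorem in the following form. The $S$-integers have infinitely many prime elements with prescribed square classes at $S$ and prescribed unit square classes at finitely many other primes.

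Choose an $S$-trivial $t$ with $P_t$ rich. For each line with $\Delta_\ell \neq \Delta$, we include in $P_t$ many split primes at which $\Delta_\ell$ is not a square. Such primes exist because $E$ is reduced. By \eqref{eTau}, we may thus assume that $\tau(E^t, \ell) \leq -2$ for these lines. For the other lines, $\tau(E^t, \ell) \leq 0$.

Choose $\q \in P_t$ with $V_\q = V^G$. Put $I := P_t \setminus \{\q\}$ and $y(u) := (u_\p - u_\q)_{\p \in I}$. Then $(Y_t, B_t, y)$ is a frame in which $R_0$ is the space $V^G$ of constant vectors. Its excess is odd, by Lemmas \ref{lParity} and \ref{lRadical}. We have $Y_\ell = Z_\ell + R_0$. This equals $Z_\ell$ if $K' \neq K$, and it contains $Z_\ell$ with codimension $1$ if $K' = K$. In both cases Lemma \ref{lDefect} gives $\df Y_\ell \leq \dim V^G$. So the frame is admissible.

We claim that every extension $(\sigma, d)$ of this frame is again the frame of a twist. By Chebotarev's theorem, there is a new prime $\p$ of trivial class whose symbols $A_{\p\p'}$, for $\p' \in I$, induce the map $\sigma$. Choose a new prime element $q'$ such that $t' := tpq'/q$ has the same square classes as $t$ at $S \cup I$. We may also prescribe $[t'/p, \p]$ freely. The prime $(q')$ has the same class as $\q$ and takes over its role. The constant vectors lie in the radical, and the form on $Y_t \cap V_I$ is unchanged by Lemma \ref{lCompare}. So the frame of $t'$ is an extension with vector $\sigma$, and \eqref{eDiag} lets us obtain either value of $d$. This proves the claim.

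Repeated use of Lemma \ref{lChain}(ii) and (iii) now gives an $S$-trivial $t$ with $P_t$ rich whose frame is spread and has excess $1$. The curve $E^t$ satisfies $(K1)$ by \eqref{eTau}, and $(K2)$ by Lemma \ref{lRadical}. Since the frame is spread, $(K3)$ holds with $P_0 = P_t$.
\end{proof}

\section{Proof of Corollary \ref{cCount}}
\label{sCor}
Isogenous curves have the same rank, and multiplication by a fixed square class changes $|t|$ by a bounded factor. So we may assume that $E$ is auxiliary. The proof of Theorem \ref{tMain} gives $\gg N^{2n}$ ratios $a/b$ of suitable pairs with $\rk E^t(K) = 1$. Each of them has $|t| \ll N^{4n}$.

The square class of $t$ determines the large primes, and they can be labelled in $O(1)$ ways. Suppose that $(a, b)$ and $(a', b')$ have the same labelled large primes. Then all these primes divide $ab' - a'b$. The product of their norms is $\gg N^{4n - 4\epsilon}$, whereas $ab' - a'b$ has norm $O(N^{2n})$. Hence $a/b = a'/b'$. So we obtain $\gg N^{2n}$ distinct square classes. Taking $N$ to be a small multiple of $X^{1/(4n)}$ proves the corollary. \qed

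\begin{thebibliography}{99}
\bibitem{AW} N. Achenjang and K. Woo. Prime values of linear forms and a quadratic form: one proof and two arithmetic applications. arXiv:2611.16062.
\bibitem{Bor} G. Bortolussi. Ranks of fibers in random elliptic surfaces. arXiv:2611.11432.
\bibitem{DD1} T. Dokchitser and V. Dokchitser. Elliptic curves with all quadratic twists of positive rank. \emph{Acta Arith.} 137 (2009).
\bibitem{DD2} T. Dokchitser and V. Dokchitser. Root numbers and parity of ranks of elliptic curves. \emph{J. Reine Angew. Math.} 658 (2011).
\bibitem{FH} N. Frantzikinakis and B. Host. Higher order Fourier analysis of multiplicative functions and applications. \emph{J. Amer. Math. Soc.} 30 (2017).
\bibitem{GR} S. W. Graham and C. J. Ringrose. Lower bounds for least quadratic non-residues. In \emph{Analytic number theory}, Progr. Math. 85, 1990.
\bibitem{GS} B. Green and M. Sawhney. Primes of the form $p^2 + nq^2$. arXiv:2410.04189.
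\bibitem{GT} B. Green and T. Tao. Linear equations in primes. \emph{Ann. of Math.} 171 (2010).
\bibitem{IK} H. Iwaniec and E. Kowalski. \emph{Analytic number theory}. American Mathematical Society, 2004.
\bibitem{Kai} W. Kai. Linear patterns of prime elements in number fields. arXiv:2306.16983.
\bibitem{Kane} D. Kane. On the ranks of the $2$-Selmer groups of twists of a given elliptic curve. \emph{Algebra Number Theory} 7 (2013).
\bibitem{Kat} I. K\'atai. A remark on a theorem of H. Daboussi. \emph{Acta Math. Hungar.} 47 (1986).
\bibitem{Kla} Z. Klagsbrun. Elliptic curves with a lower bound on $2$-Selmer ranks of quadratic twists. \emph{Math. Res. Lett.} 19 (2012).
\bibitem{KMR} Z. Klagsbrun, B. Mazur and K. Rubin. Disparity in Selmer ranks of quadratic twists of elliptic curves. \emph{Ann. of Math.} 178 (2013).
\bibitem{KMR2} Z. Klagsbrun, B. Mazur and K. Rubin. A Markov model for Selmer ranks in families of twists. \emph{Compos. Math.} 150 (2014).
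\bibitem{KM} P. Koymans and A. Morgan. Constructing Jacobians of rank $1$. arXiv:2509.24937.
\bibitem{KP} P. Koymans and C. Pagano. Elliptic curves of rank one over number fields. arXiv:2505.16910.
\bibitem{KPS} P. Koymans, C. Pagano and E. Sofos. Elliptic fibrations and $3 \cdot 2^k$. Preprint, 2024.
\bibitem{OAI} OpenAI. Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves. Preprint, 2026, github.com/openai/math.
\bibitem{PR} B. Poonen and E. Rains. Random maximal isotropic subspaces and Selmer groups. \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{Sil} J. H. Silverman. Divisibility of the specialization map for families of elliptic curves. \emph{Amer. J. Math.} 107 (1985).
\bibitem{Smi22} A. Smith. The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II. arXiv:2207.05143.
\bibitem{Smi25} A. Smith. The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture. arXiv:2503.17619.
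\bibitem{SD} P. Swinnerton-Dyer. The effect of twisting on the $2$-Selmer group. \emph{Math. Proc. Cambridge Philos. Soc.} 145 (2008).
\bibitem{Wei} A. Weiss. The least prime ideal. \emph{J. Reine Angew. Math.} 338 (1983).
\bibitem{Zyw1} D. Zywina. Rank one elliptic curves and rank stability. Preprint, 2025.
\bibitem{Zyw2} D. Zywina. On the infinitude of elliptic curves over a number field with prescribed small rank. arXiv:2602.10865.
\end{thebibliography}

\end{document}
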